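\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\thesubsection}{}
\usepackage{titlesec}
\titleformat{\section}{\bf\filcenter}{\thesection.}{.5em}{}
\titleformat{\subsection}{\bf}{\thesubsection}{0em}{}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{context}[definition]{\indent}
\numberwithin{equation}{definition}
\newcommand{\Gv}{G^\vee}
\newcommand{\Bv}{B^\vee}
\newcommand{\Tv}{T^\vee}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ha}{\mathcal{H}^{\mathrm{aut}}}
\newcommand{\Hs}{\mathcal{H}^{\mathrm{spec}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
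\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\IC}{\mathrm{IndCoh}}
\newcommand{\Bim}{\mathrm{Bim}}
\newcommand{\cind}{\mbox{\rm c-Ind}}
\newcommand{\us}{\underline{s}}
\newcommand{\ut}{\underline{t}}

\title{\large\bf On the tame local Langlands correspondence\\ with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group over $\Fq$ with connected centre, and let $\ell$ be any prime not dividing $q$. We prove that the tamely monodromic affine Hecke category of $G$, with integral $\ell$-adic or mod $\ell$ coefficients, is monoidally equivalent to a category of ind-coherent sheaves on the Steinberg stack of the dual group. When $G_{\mathrm{der}}$ is simply-connected, the equivalence commutes with Frobenius. By Zhu's trace theorems, it then embeds the derived category of depth-zero representations of $G$ over a local field into ind-coherent sheaves on the stack of tame Langlands parameters, with the Gelfand-Graev representation going to the structure sheaf. Results of this kind were known in characteristic zero, and for unipotent monodromy when $\ell$ exceeds the Coxeter number.
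\end{abstract}

\tableofcontents

\section{Introduction and main results}

\begin{context}\label{problem}
{\it The problem.}\;--- Let $G$ be a split reductive group with connected centre, $W_0$ its Weyl group, and $\Gamma_G$ the Gelfand-Graev representation of $G(\Fq)$, where $q$ is a power of $p$. After inverting $p|W_0|$, Li \cite{Li} identified the endomorphism ring $\mathsf{E}_G$ of $\Gamma_G$ with the ring $\mathsf{B}_{\Gv}$ of functions on the Frobenius-fixed subscheme of $\Tv\sslash W_0$. The restriction on the coefficients was weakened in \cite{LS} and removed in \cite{Et1}.

The reason for expecting this isomorphism is a far stronger conjecture. Let $F$ be a non-archimedean local field with residue field $\Fq$, let $\Lambda$ be a ring of $\ell$-adic integers or a field of characteristic $\ell\neq p$, and let
\[
\mathcal{X}=\{(x,y)\in\Gv\times\Gv:yxy^{-1}=x^q\}/\Gv
\]
be the stack of tame Langlands parameters over $\Lambda$. The categorical local Langlands conjectures (see \cite{FS,Zhu}) predict a fully faithful functor
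\begin{equation}\label{conj}
D(G(F),\Lambda)_0\longrightarrow\IC(\mathcal{X}),\qquad \cind_{G(O_F)}^{G(F)}\Gamma_G\longmapsto\cO_{\mathcal{X}},
\end{equation}
where the source is the derived category of depth-zero representations. Zhu \cite{Zhu} showed that such a functor is obtained by taking the trace of Frobenius on an equivalence between two monoidal categories:
\begin{itemize}
\item $\Ha$, the category of tamely monodromic $\Lambda$-sheaves on $I^+\backslash LG/I^+$, where $I^+$ is the pro-unipotent radical of an Iwahori subgroup of the loop group (\S\,\ref{aut-def});
\item $\Hs$, the category of ind-coherent sheaves on the Steinberg stack of $\Gv$ whose support lies over the tame characters (\S\,\ref{spec-datum}).
\end{itemize}
Our goal is to construct this equivalence for every $\ell\neq p$.
\end{context}

\begin{context}
{\it First analysis.}\;--- Both categories are generated by invertible objects $\nabla_w$ indexed by the extended affine Weyl group. Both act on a category containing an object $m$ which plays the role of $\Gamma_G$: a Whittaker sheaf on one side, and the structure sheaf of the Steinberg section on the other. The endomorphisms of $m$ form a completion $R$ of the ring of functions on $\Tv$, so $\Hom(m,K\star m)$ is an $R$-bimodule for every object $K$.

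We shall see that five properties of these data determine the monoidal category, and that its description by bimodules then follows formally. The substance lies in checking the properties on the spectral side, above all the vanishing of $\RHom(\one,\nabla_w)$ for $w\neq1$ and the braid relations. We deduce both from one estimate of torus weights on Bott-Samelson varieties. This estimate does not see the characteristic of $\Lambda$.
\end{context}

\begin{context}\label{main}
{\sc Main results.}\;--- {\it Let $G$ be split with connected centre, let $\ell\neq p$, and let $\Lambda$ be a finite field of characteristic $\ell$ or the ring of integers of a finite extension of $\mathbb{Q}_\ell$, as in \S\,\ref{notation}.
\begin{enumerate}[\normalfont (a)]
\item {\normalfont [see \S\,\ref{proof-a}]} There is a monoidal equivalence of $\infty$-categories
\[
\Ha\xrightarrow{\;\sim\;}\Hs
\]
which is the identity on $R$ and matches the objects $\nabla_w$. In particular, the costandard sheaf of a dominant cocharacter $\lambda$ goes to the line bundle $\cO(\lambda)$ on the diagonal.
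\end{enumerate}
Suppose moreover that $\Lambda$ is large enough and that
\begin{equation}\label{star}
G_{\mathrm{der}}\mbox{ is simply-connected,\quad or\quad}G\mbox{ is adjoint and }\ell\nmid|\pi_1(G)|.
\end{equation}
\begin{enumerate}[\normalfont (a),start=2]
\item {\normalfont [see \S\,\ref{proof-b}]} The equivalence in (a) commutes with Frobenius. For $F=\Fq(\!(t)\!)$, it induces a fully faithful functor
\[
\mathrm{Shv}^{\mathrm{tame}}(\mathrm{Isoc}_G,\Lambda)\longrightarrow\IC(\mathcal{X})
\]
from Zhu's tame local Langlands category, taking affine Deligne-Lusztig inductions to spectral Deligne-Lusztig inductions.
\item {\normalfont [see \S\,\ref{proof-c}]} For every $F$ with residue field $\Fq$, there is a fully faithful functor (\ref{conj}).
\end{enumerate}}

No prime $\ell\neq p$ is excluded in (a), nor in (b) and (c) when $G_{\mathrm{der}}$ is simply-connected. For instance, all three statements hold for $E_8$ with $\ell=2,3,5$.

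Two expected properties are not proved here. We do not compare our equivalence with Gaitsgory's central functor. The Frobenius structure in (b) involves a choice (\S\,\ref{frob-spec}), and we make no claim of compatibility with Hecke operators or with Fargues-Scholze parameters. Nor do we describe the image in (b) by singular support.
\end{context}

\begin{context}
{\it Motivation.}\;--- Statement (a) is the tamely ramified local geometric Langlands correspondence with integral coefficients. In characteristic zero, it is due to Bezrukavnikov \cite{Bez} for unipotent monodromy and to Dhillon and Taylor \cite{DT} for general monodromy, in the Betti setting. Over $\overline{\mathbb{F}_\ell}$, Bezrukavnikov and Riche \cite{BR2,BR3} proved the unipotent case when $\ell$ exceeds the Coxeter numbers of the simple factors, excluding also $\ell=19$ in type $E_7$ and $\ell=31$ in type $E_8$. Accordingly, Zhu's correspondence \cite{Zhu} is available for tame representations over $\overline{\mathbb{Q}_\ell}$, and for unipotent representations over $\overline{\mathbb{F}_\ell}$ under those restrictions. The general modular equivalence, with further compatibilities, is taken as a hypothesis by Sempliner and Yang \cite{SY}, who report work in progress on it by X.\;Li and J.\;Niu.

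Our method has several sources. Describing a Hecke category by a functor to bimodules is Soergel's idea, and our bimodules are a multiplicative version of Abe's \cite{Abe}. Such functors were constructed for Kac-Moody groups in \cite{BY} and \cite{EE}, and were used for the affine Hecke category in \cite{BR2,BR3}. The kernels of Section \ref{sec-spec} are the group versions of those in \cite{BR1}, and the use of their Bott-Samelson products follows \cite{MR}. The weight estimate is of the type used by Teleman \cite{Tel} and Halpern-Leistner \cite{HL}.
\end{context}

\begin{context}
{\it Plan of the article.}\;--- Section \ref{sec-rec} defines Hecke data and proves that any two are equivalent. Sections \ref{sec-aut} and \ref{sec-spec} show that $\Ha$ and $\Hs$ are Hecke data. Section \ref{sec-tr} passes to traces of Frobenius and identifies the image of the Gelfand-Graev representation.
\end{context}

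\begin{context}
{\it A graphical summary.}\;--- Below, $\mathcal{S}$ is the category of bimodules of \S\,\ref{bim}. The two upper arrows are monoidal quotient functors with the same kernel, and the vertical arrows are trace functors.
\[
\begin{tikzcd}
&&\mathrm{Ind}\,K^b(\mathcal{S})\arrow[ld,twoheadrightarrow]\arrow[rd,twoheadrightarrow]&\\
&\Ha\arrow[rr,"\sim"]\arrow[d]&&\Hs\arrow[d]\\
D(G(F),\Lambda)_0\arrow[r,hookrightarrow]&\mathrm{Shv}^{\mathrm{tame}}(\mathrm{Isoc}_G,\Lambda)\arrow[rr,hookrightarrow]&&\IC(\mathcal{X})
\end{tikzcd}
\]
\end{context}

\begin{context}\label{notation}
{\it Notation and convention.}\;--- Functors between stable categories and fibre products of stacks are derived. A thick subcategory is a stable subcategory closed under direct summands.

{\it Root data.}\;--- Fix $T\subset B\subset G$ and the dual groups $\Tv\subset\Bv\subset\Gv$ over $\Lambda$. Since the centre of $G$ is connected, $\Gv_{\mathrm{der}}$ is simply-connected. Put $X=X_*(T)=X^*(\Tv)$. Let $W=X\rtimes W_0$ be the extended affine Weyl group, with length $|\cdot|$, simple reflections $S$, finite simple reflections $S_0$ and length-zero subgroup $\Omega\simeq\pi_1(G)$. As in \cite[\S\,2.2]{MR}, the translation $t_\lambda$ by a dominant $\lambda$ has minimal length in $W_0t_\lambda$. For $s\in S$, let $\pm\alpha_s\in X$ be the roots of $\Gv$ whose reflection is the image of $s$ in $W_0$.

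{\it Coefficients.}\;--- We assume that $\Lambda$ contains a primitive $p$-th root of unity and a square root of $q$. Put $A=\Lambda[X]=\cO(\Tv)$; the group $W$ acts on $A$ through $W_0$. Fix an integer $N$ prime to $p\ell$. Let $\Theta$ be the finite set of closed points of the special fibre of $\Tv$ killed by $N$, and let $R$ be the completion of $A$ along $\Theta$. It is a complete semilocal regular ring, and $e^\lambda\mapsto e^{q\lambda}$ defines an automorphism $[q]$ of $R$.

We always work with monodromy in $\Theta$. The full tame categories are products of blocks indexed by $W_0$-orbits of closed points, and each orbit lies in some $\Theta$, so nothing is lost.

{\it Supports.}\;--- An ideal $J\subset R$ is {\it small} if $R/J$ is finite over $\Lambda$. We write $\mathrm{Kos}(J)$ for the Koszul complex on a set of generators of $J$. Let $\mathfrak{Z}\subset\Tv$ be the union of the $V(J)$ with $J$ small, and let $D_{\mathfrak{Z}}(R)$ be the derived category of $R$-modules supported on $\mathfrak{Z}$. It is monoidal, compactly generated by the $\mathrm{Kos}(J)$, and its unit is the local cohomology complex $\RG_{\mathfrak{Z}}R$. We have $\RHom(\RG_{\mathfrak{Z}}R,\RG_{\mathfrak{Z}}R)=\varprojlim_JR^\wedge_J=R$.
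\end{context}

\section{Bimodules and a recognition theorem}\label{sec-rec}

\subsection{Hecke data}

\begin{context}\label{bim}
{\it The category $\mathcal{S}$.}\;(Compare \cite{Abe}.)\;--- Put $a_s=1-e^{\alpha_s}$, and let $a$ be the product of the $1-e^\alpha$ over all roots $\alpha$ of $\Gv$. These are nonzerodivisors of $R$, the element $a$ is $W_0$-invariant, and $r\equiv s(r)\bmod a_s$ for $r\in R$. Since $\Theta$ consists of points of order prime to $p$, the element $[q]a_s$ is a unit multiple of $a_s$.

An object of $\Bim$ is an $R$-bimodule $M$, finitely generated and projective on the left, with a decomposition into sub-bimodules
\[
M[1/a]=\bigoplus_{w\in W}M^w,\qquad xr=w(r)x\quad(x\in M^w,\ r\in R).
\]
Morphisms are bimodule maps respecting the decompositions. The tensor product over $R$ makes $\Bim$ monoidal. Let $R_w$ be the object which is free of rank one and placed in degree $w$, and put
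\[
R(s)=\{(f,g)\in R_1\oplus R_s:f\equiv g\bmod a_s\}\qquad(s\in S).
\]
We denote by $\mathcal{S}\subset\Bim$ the full subcategory generated by the $R(s)$ and the $R_\omega$ ($\omega\in\Omega$) under tensor products, finite sums and summands. Twisting both actions by $[q]$ is a monoidal autoequivalence of $\Bim$ preserving $\mathcal{S}$.
\end{context}

\begin{context}\label{datum}
{\it Definition of a Hecke datum.}\;--- Let $(\cH,\star,\one)$ be a presentable stable $\Lambda$-linear monoidal $\infty$-category, with $\star$ preserving colimits in each variable and with an identification $\RHom(\one,\one)=R$. Every object then carries a left and a right action of $R$. Let $\nabla_w$ ($w\in W$) be invertible objects, and put $\Delta_w=(\nabla_{w^{-1}})^{-1}$ and $h(K)=\RHom(\one,K)$. Let $m$ be an object of a stable left $\cH$-module category $\mathcal{M}$. We call this a {\it Hecke datum} if the following hold.
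\begin{enumerate}[(H1)]
\item $\nabla_1=\one$, and $\nabla_v\star\nabla_w\simeq\nabla_{vw}$ whenever $|vw|=|v|+|w|$. The right action of $r\in R$ on $\nabla_w$ is the left action of $w(r)$.
\item $h(\nabla_w)=0$ for $w\neq1$.
\item For each $s\in S$ there is a triangle $\Delta_s\to\nabla_s\to\one/a_s$, where $\one/a_s$ is the cone of $a_s:\one\to\one$.
\item The map $R\to\RHom(m,m)$ is an isomorphism, and $\nabla_w\star m\simeq m$ for all $w$.
\item The objects $\mathrm{Kos}(J)\star\nabla_w$, for $J$ small, are compact and generate $\cH$.
\end{enumerate}
A {\it Frobenius structure} is a monoidal autoequivalence $\phi$ of $\cH$, together with a compatible autoequivalence of $\mathcal{M}$, such that $\phi$ acts on $R$ by $[q]$, $\phi\nabla_w\simeq\nabla_w$ and $\phi m\simeq m$.

Let $\cH^0$ be the thick subcategory generated by the $\nabla_w$. By (H1) and (H3), it is stable under $\star$ and contains the $\Delta_w$. Let $\mathcal{P}\subset\cH^0$ be the smallest full subcategory containing the $\nabla_w$ and $\Delta_w$ and closed under $\star$, extensions and summands.
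\end{context}

\begin{context}\label{V}
{\sc Lemma.}\;--- {\it The formula $\V(K)=\Hom(m,K\star m)$ defines a monoidal functor $\V:\mathcal{P}\to\Bim$, which turns triangles into short exact sequences and satisfies $\V(\nabla_w)\simeq R_w$. For $K\in\mathcal{P}$, it induces a bijection $\Hom(\one,K)[1/a]\to\V(K)^1$.}

{\it Proof.} (1) By (H4), $K\star m$ is a summand of a finite sum of copies of $m$ for every $K\in\mathcal{P}$. Hence $\V(K)$ is a bimodule, finitely generated and projective on the left, and $\V$ is exact. For the same reason, the map
\[
\V(K)\otimes_R\V(K')\longrightarrow\V(K\star K'),\qquad f\otimes f'\longmapsto(K\star f')\circ f
\]
is bijective. It is evidently associative and unital.

(2) It remains to define the decomposition. The left and right actions of $a$ agree on each $\nabla_w$, so their difference is nilpotent on each object of $\cH^0$. The objects on which $a$ is nilpotent therefore form a two-sided ideal. The quotient $\cH^0[1/a]$ is monoidal, and its morphism groups are obtained from those of $\cH^0$ by inverting $a$.

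In this quotient $\Delta_s\simeq\nabla_s$ by (H3). Hence $\nabla_v\star\nabla_w\simeq\nabla_{vw}$ for all $v,w$. By (H2), the complex $\RHom(\nabla_v,\nabla_w)[1/a]$ is then $R[1/a]$ if $v=w$, and zero otherwise. Thus every $K\in\mathcal{P}$ has a canonical decomposition $\bigoplus_wK^w$ in $\cH^0[1/a]$, with $K^w$ a summand of a sum of copies of $\nabla_w$. This decomposition is functorial and compatible with $\star$. Put $\V(K)^w=\V(K^w)[1/a]$. The remaining assertions follow from (H1) and (H4). \qed
\end{context}

\subsection{Uniqueness of Hecke data}

\begin{context}\label{Xi}
{\it The category $\mathcal{T}$.}\;--- Given a triangle as in (H3), let $\Xi_s$ be the fibre product of $\nabla_s$ and $\one$ over $\one/a_s$. It fits into triangles
\begin{equation}\label{two}
\one\to\Xi_s\to\nabla_s,\qquad\Delta_s\to\Xi_s\to\one.
\end{equation}
Being an extension of invertible objects, $\Xi_s$ is dualizable. Dualizing (\ref{two}) shows that its left and right duals also fit into triangles of both forms. Let $\mathcal{T}\subset\mathcal{P}$ be the full subcategory generated by all such $\Xi_s$ and the $\nabla_\omega$ ($\omega\in\Omega$) under $\star$, finite sums and summands. The thick subcategory generated by $\mathcal{T}$ is $\cH^0$.
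\end{context}

\begin{context}\label{ff}
{\sc Proposition.}\;--- {\it For $K,K'\in\mathcal{T}$, the complex $\RHom(K,K')$ is concentrated in degree $0$. The functor $\V$ is a monoidal equivalence $\mathcal{T}\xrightarrow{\sim}\mathcal{S}$.}

{\it Proof.} (1) Call an object {\it $\nabla$-filtered} if it is an iterated extension of objects $\nabla_w$. If $|sw|>|w|$, the first triangle of (\ref{two}) makes $\Xi_s\star\nabla_w$ an extension of $\nabla_{sw}$ by $\nabla_w$. If $|sw|<|w|$, the second makes it an extension of $\nabla_w$ by $\nabla_{sw}$. So left convolution with $\Xi_s$ preserves $\nabla$-filtered objects. The same is true for the duals of $\Xi_s$ and for the $\nabla_\omega$.

(2) Let $L$ be $\nabla$-filtered. By (H2) and induction on the filtration, $h(L)$ is concentrated in degree $0$, and $\Hom(\one,L)\to\V(L)$ is injective with free cokernel. Indeed, for $L=\nabla_w$ this map is bijective if $w=1$ and has zero source otherwise. By \S\,\ref{V}, its image becomes $\V(L)^1$ after inverting $a$. Since the cokernel has no $a$-torsion,
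\[
\Hom(\one,L)=\V(L)\cap\V(L)^1=\Hom_{\Bim}(R_1,\V(L)).
\]

(3) Let $K,K'$ be products of generators of $\mathcal{T}$. Then $\RHom(K,K')=h(K^\vee\star K')$ for the appropriate dual $K^\vee$, and $K^\vee\star K'$ is $\nabla$-filtered by (1). The monoidal functor $\V$ respects duals. So (2) gives both the first assertion and the full faithfulness of $\V$ on $\mathcal{T}$.

(4) By (H3) and (H4), the map $\V(\nabla_s)\to\Hom(m,(\one/a_s)\star m)=R/a_s$ is surjective, and $\V(\Xi_s)$ is the fibre product of $\V(\nabla_s)$ and $R$ over $R/a_s$. As $R$ is semilocal, some generator of $\V(\nabla_s)$ maps to $1$. Hence $\V(\Xi_s)\simeq R(s)$, and the essential image of $\mathcal{T}$ is $\mathcal{S}$. \qed
\end{context}

\begin{context}\label{recognition}
{\sc Theorem.}\;--- {\it For every Hecke datum, $\cH^0\simeq K^b(\mathcal{S})$ as monoidal $\infty$-categories. Any two Hecke data have monoidally equivalent categories $\cH$, by an equivalence which is the identity on $R$ and matches the $\nabla_w$. If both have Frobenius structures, the equivalence commutes with $\phi$.}

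{\it Proof.} (1) By \S\,\ref{ff}, $\mathcal{T}$ is an ordinary additive monoidal category equivalent to $\mathcal{S}$. Its inclusion extends to an exact monoidal functor $K^b(\mathcal{S})\to\cH$, by the universal property of the stable envelope. This functor is fully faithful, again by \S\,\ref{ff}, and its image is $\cH^0$. The object $\nabla_s$ corresponds to the cone of the inclusion $R_1\to R(s)$, $r\mapsto(a_sr,0)$.

(2) Let $\Psi:\mathcal{K}=\mathrm{Ind}\,K^b(\mathcal{S})\to\cH$ be the colimit-preserving monoidal extension. Let $\mathcal{K}_1\subset\mathcal{K}$ be the localizing subcategory generated by the objects $c=\mathrm{Kos}(J)\otimes M$, with $J$ small and $M\in\mathcal{S}$. By (H5), $\Psi$ restricts to an equivalence $\mathcal{K}_1\simeq\cH$. Moreover $\RHom(c,x)=\RHom(\Psi c,\Psi x)$ for all $x\in\mathcal{K}$, since this holds on $K^b(\mathcal{S})$ and both sides commute with colimits in $x$. So $\Psi$ is right adjoint to $\cH\simeq\mathcal{K}_1\subset\mathcal{K}$. It therefore exhibits $\cH$ as the monoidal quotient $\mathcal{K}/\mathcal{K}_1^\perp$, which does not depend on the datum.

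(3) A Frobenius structure preserves $\mathcal{T}$, because it carries a triangle as in (H3) to another one. An isomorphism $\phi m\simeq m$ gives a monoidal natural isomorphism from the twist of $\V(K)$ by $[q]$ to $\V(\phi K)$. Thus $\phi$ corresponds to the twist by $[q]$ on $\mathcal{S}$. The constructions in (1) and (2) are functorial, so the last assertion follows. \qed
\end{context}

\section{The automorphic side}\label{sec-aut}

\subsection{The affine Hecke category}

\begin{context}\label{aut-def}
{\it Definition of $\Ha$.}\;\cite[\S\S\,4.1\,-\,4.2]{Zhu} --- Let $k=\overline{\Fq}$, let $LG$ be the loop group of $G$ over $k$, and let $I=TI^+$ be the Iwahori subgroup. We use ind-constructible $\Lambda$-sheaves as in loc.\;cit., so that sheaves on an ind-scheme form the limit under $!$-restriction. Fix a generator of the tame fundamental group of $\mathbb{G}_m$. The Mellin transform then identifies tamely monodromic sheaves on $T$ with monodromy in $\Theta$, under convolution, with $D_{\mathfrak{Z}}(R)$.

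The category $\Ha$ consists of the sheaves on $I^+\backslash LG/I^+$ which are monodromic, with monodromy in $\Theta$. It is monoidal under convolution. Its unit $\one$ is the ind-local system $\RG_{\mathfrak{Z}}R$ on $I$. Transport this system to the stratum $I\dot wI$, shift it by $|w|$, and let $\nabla_w$ and $\Delta_w$ be its $*$- and $!$-extensions.

We recall two standard facts (loc.\;cit.; see \cite[\S\,4.3]{BY} for the prototype). First, $\nabla_v\star\nabla_w\simeq\nabla_{vw}$ when lengths add, and $\Delta_{w^{-1}}$ is inverse to $\nabla_w$. Second, the extensions of constructible monodromic sheaves on strata are compact generators. This gives (H1) and (H5).

Property (H2) holds because a $*$-extension has zero $!$-restriction to the other strata. For (H3), the cone of $\Delta_s\to\nabla_s$ is the $*$-restriction of $\nabla_s$ to $I$. The monodromy of $\nabla_s$ around this divisor is $e^{\pm\alpha_s}$, so the restriction is $\one/a_s$. It remains to construct $m$.
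\end{context}

\subsection{The Whittaker object}

\begin{context}\label{omega}
{\sc Lemma.}\;(Compare \cite[Sec.\;1]{HNY}.)\;--- {\it For $s\in S$, fix a Chevalley generator $f_s$ of the corresponding negative affine root space. The group $\Omega$ lifts to a subgroup $\dot\Omega\subset N_G(T)(k[t^{\pm1}])$ which permutes the $f_s$. Under (\ref{star}), it can be chosen in $N_G(T)(\Fq[t^{\pm1}])$.}

{\it Proof.} Work over $\mathbb{Z}$ and put $\xi=\sum_sf_s$. A lift $g\in N_G(T)(\mathbb{Z}[t^{\pm1}])$ of $\omega\in\Omega$ satisfies $\mathrm{Ad}(g)\xi=\sum c_sf_s$ with $c_s=\pm1$. Since the centre is connected, we may multiply $g$ by an element of $T(\mathbb{Z})$ so that $c_s=1$ for $s\in S_0$. By Kostant \cite{Kos}, $\xi$ is regular semisimple over $\mathbb{Q}(t)$. Moreover, in each simple factor, a fundamental invariant of top degree takes on $\sum c_sf_s$ a value which is a nonzero multiple of the coefficient of the affine node. This value is unchanged by $\mathrm{Ad}(g)$, so all the $c_s$ equal $1$.

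The lifts fixing $\xi$ thus form an extension of $\Omega$ by $Z(G)(\mathbb{Z})$. It is commutative, because it lies in the torus centralizing $\xi$. It splits if $\Omega$ is free or if $Z(G)=1$, which covers (\ref{star}). In general it splits after pushing out to the divisible group $Z(G)(k)$. \qed
\end{context}

\begin{context}\label{whit}
{\it Definition of $m$.}\;--- Let $I^-$ be the ind-group opposite to $I^+$, that is, the preimage of the opposite maximal unipotent subgroup in $G_{\mathrm{sc}}[t^{-1}]$. Let $\psi:I^-\to\mathbb{G}_a$ be the affine generic character given by the sum of the coordinates along the $f_s$. It is fixed by $\dot\Omega$. Let $\mathcal{L}$ be a nontrivial Artin-Schreier sheaf on $\mathbb{G}_a$.

The quotient $I^+\backslash LG/\dot\Omega$ is identified with the neutral component of $I^+\backslash LG$. Up to a universal homeomorphism, it contains the big cell $T\times I^-$ as an open subset; call the inclusion $j$. Let $\mathcal{M}$ be the category of sheaves on $I^+\backslash LG/\dot\Omega$ which are monodromic for the left action of $T$, with monodromy in $\Theta$. It is a left $\Ha$-module. Put
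\[
m=j_*(\one\boxtimes\psi^!\mathcal{L}).
\]
\end{context}

\begin{context}\label{aut-datum}
{\sc Proposition.}\;--- {\it The object $m$ satisfies (H4), so $\Ha$ is a Hecke datum. Under (\ref{star}), the Frobenius of $LG$ gives it a Frobenius structure.}

{\it Proof.} (1) The intersection of $I^-$ with a Schubert variety is contracted to a point by a cocharacter of the product of $T$ and the loop rotation group. Its cohomology is therefore $\Lambda$. Hence $!$-pullback along $T\times I^-\to T$ is fully faithful. So are $j_*$ and twisting by $\psi^*\mathcal{L}$. Thus $\RHom(m,m)=\RHom(\one,\one)=R$.

(2) Convolution with $\nabla_\omega$ is pushforward along $x\mapsto\dot\omega x\dot\omega^{-1}$. This map preserves $T$, $I^-$, $\psi$ and the unit object on $T$. So $\nabla_\omega\star m\simeq m$.

(3) Let $s\in S$, let $P_s$ be the corresponding parahoric subgroup, and let $L_s$ be its reductive quotient, with root groups $U_{\pm s}$. Write $I^-=U_{-s}\ltimes I^{-,s}$. The open subset
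\[
I^+\backslash P_sI^{-,s}\simeq(U_s\backslash L_s)\times I^{-,s}
\]
is a union of fibres of the projection to $P_s\backslash LG$, so convolution with $\nabla_s$ commutes with $*$-extension from it. The object $m$ is the $*$-extension of $m_s\boxtimes(\psi|_{I^{-,s}})^!\mathcal{L}$, where $m_s$ is the analogous Whittaker sheaf on $U_s\backslash L_s$. It suffices to show that $\nabla_s\star m_s\simeq m_s$.

This is the usual calculation in rank one. A $(U_{-s},\psi)$-equivariant sheaf on $U_s\backslash L_s$ vanishes on the closed cell, where $U_{-s}$ acts trivially. It is thus determined by its restriction to $T$. Up to translation and inversion, the restriction of $\nabla_s\star m_s$ is the convolution of $\one$ with the pushforward of $\mathcal{L}[1]$ along $\alpha_s:\mathbb{G}_m\to T$. For a tame local system $\mathcal{E}$ of rank one, the cohomology of $\mathcal{E}\otimes\mathcal{L}$ on $\mathbb{G}_m$, with or without supports, has rank one and lies in degree $1$. Applied to the universal system over $R$, this gives a perfect complex whose fibres at closed points are one-dimensional in degree $1$. The convolution is therefore tensoring with a free $R$-module of rank one, and $\nabla_s\star m_s\simeq m_s$.

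(4) Under (\ref{star}), all the data in \S\,\ref{whit} are defined over $\Fq$, by \S\,\ref{omega}. Frobenius thus preserves $m$ and the $\nabla_w$ up to isomorphism. It acts on $R$ by $[q]^{\pm1}$; we take for $\phi$ the direction which gives $[q]$. \qed
\end{context}

\section{The spectral side}\label{sec-spec}

\subsection{The Steinberg stack}

\begin{context}\label{spec-def}
{\it Convolution.}\;--- Let $\mathcal{B}=\Gv/\Bv$, with base point $x_0$. Let $Y$, $Y_B$ and $Y_s$ be the adjoint quotient stacks of $\Gv$, of $\Bv$ and of the minimal parabolic subgroup $P_s^\vee$ ($s\in S_0$). They are smooth over $\Lambda$, with trivial canonical bundles. Write $\pi:Y_B\to Y$ and $\pi_s:Y_B\to Y_s$ for the natural proper maps. The Steinberg stack is
\[
\St=Y_B\times_YY_B=\{(b,x)\in\Bv\times\mathcal{B}:bx=x\}/\Bv.
\]
Over the Schubert cell of $w\in W_0$ lies the smooth stratum $\St_w$, which is the adjoint quotient of $\Bv\cap{}^w\Bv$. All strata have the expected dimension, so $\St$ is a classical local complete intersection. The closed stratum $\St_1$ is the diagonal $Y_B$.

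Convolution makes $\mathcal{C}=\IC(\St)$ monoidal, with unit $\one=\cO_{\St_1}$, and preserves coherence. We again write $h(K)=\RHom(\one,K)$. For $\lambda\in X$, let $\cO(\lambda)$ be the line bundle on $Y_B$ given by the character $-\lambda$, and let $\theta_\lambda\in\mathcal{C}$ be its pushforward to $\St$.

The word {\it weight} will refer to the sum of the positive coroots, a cocharacter of $\Tv$ which is positive on the roots of $\Bv$. The ring $\cO(\Bv)$, under conjugation, has weights $\leq0$, and its part of weight $0$ is $A$. Let $M$ be a bounded below complex of $\Bv$-modules whose cohomology has weights $\leq0$, and let $M_0$ be its part of weight $0$. The cobar complex of the unipotent radical shows that
\begin{equation}\label{Bcoh}
\RG(\Bv,M)=\RG(\Tv,M_0).
\end{equation}
\end{context}

\begin{context}\label{section}
{\it The Steinberg section.}\;\cite{St1}\cite[Sec.\;2]{BR2} --- Put $\Sigma=\Tv\sslash W_0$. Since $\Gv_{\mathrm{der}}$ is simply-connected, the map $\Gv\to\Sigma$ is smooth on the regular locus and has a section $\sigma$ with values in this locus. Over the regular locus, $Y_B\to Y\times_\Sigma\Tv$ is a proper, quasi-finite and birational morphism of smooth stacks, hence an isomorphism. Thus $Y_B\times_{Y,\sigma}\Sigma=\Tv$.

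The category $\mathcal{C}$ acts by convolution on $\IC(Y_B)$ and on $\IC(Y_B\times_Y\Sigma)=D(A)$, compatibly with pullback. We take $m=A$, the pullback of $\cO_{Y_B}$. Line bundles on $\Tv$ are trivial, so $\theta_\lambda\star m\simeq m$.
\end{context}

\begin{context}\label{rank-one-def}
{\it Kernels in rank one.}\;--- Let $s\in S_0$, and choose $\lambda\in X$ pairing to $1$ with the coroot of $s$. Then $P_s^\vee/\Bv$ is the projective line of a two-dimensional representation $V$ of $P_s^\vee$. Its tautological subbundle and quotient bundle are $\cO(s\lambda)$ and $\cO(\lambda)$.

Consider $\mathcal{Y}_s=Y_B\times_{Y_s}Y_B\subset\St$. In the $\mathbb{P}^1$-bundle $(\Bv\times P_s^\vee/\Bv)/\Bv$ over $Y_B$, it is the zero locus of the section $v\mapsto bv\wedge v$ of the relative tangent bundle $L$. This section vanishes on the diagonal divisor $D=\St_1$. Dividing by the equation of $D$ gives a section of $L(-D)$, whose zero locus we call $\mathcal{Y}_s'$.

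On $D$, the new section is the difference of the two eigenvalues of $b$ on $V$, which is a unit multiple of $a_s$. So $D\cap\mathcal{Y}_s'$ is a Cartier divisor both in $D$ and in $\mathcal{Y}_s'$. In particular $\mathcal{Y}_s'$ is the closure of $\St_s$, and is symmetric in the two factors. Put
\[
\Xi_s=\cO_{\mathcal{Y}_s},\qquad\nabla_s=\cO_{\mathcal{Y}_s'},\qquad\Delta_s=\cO_{\mathcal{Y}_s'}(-D).
\]
These fit into exact sequences as in (\ref{two}) and (H3). The two actions of $A$ on $\nabla_s$ differ by $s$, since this is so on $\St_s$.
\end{context}

\begin{context}\label{rank-one}
{\sc Lemma.}\;--- {\it Let $s\in S_0$ and $\mu\in X$, and let $\langle\mu,s\rangle$ be the pairing of $\mu$ with the coroot of $s$.
\begin{enumerate}[\normalfont (a)]
\item $\nabla_s\star\cO_{Y_B}\simeq\cO_{Y_B}\simeq\Delta_s\star\cO_{Y_B}$, and hence $\nabla_s\star m\simeq m\simeq\Delta_s\star m$.
\item $\Delta_s$ is inverse to $\nabla_s$.
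\item $\nabla_s\star\theta_\mu\simeq\theta_\mu\star\nabla_s$ if $\langle\mu,s\rangle=0$, and $\theta_\mu\simeq\nabla_s\star\theta_{s\mu}\star\nabla_s$ if $\langle\mu,s\rangle=1$.
\end{enumerate}}

{\it Proof.} (a) On the $\mathbb{P}^1$-bundle, $\nabla_s$ is the cone of $L^{-1}(D)\to\cO$, and $\Delta_s$ is the cone of $L^{-1}\to\cO(-D)$. The bundles $L^{-1}(D)$ and $\cO(-D)$ have degree $-1$ on the fibres, and $L^{-1}$ is the relative canonical bundle. So $\nabla_s$ and $\Delta_s$ both push forward to $\cO_{Y_B}$.

(b) Left convolution with $\Xi_s$ is $\pi_s^*\pi_{s*}$ in the first variable. By (a) and symmetry, $\Xi_s\star\Delta_s\simeq\Xi_s$. Hence $\nabla_s\star\Delta_s$ is the cone of some map $f:\Delta_s\to\Xi_s$.

There is no nonzero map $\Delta_s\to\one$, since its image would be killed by $a_s$. Also $\mathrm{End}(\Delta_s)=\Gamma(\mathcal{Y}_s',\cO)=A$, by (a) and (\ref{Bcoh}). So $f$ is $r$ times the inclusion, for some $r\in A$. Acting on $m$, we find by (a) that $r$ times a split injection $A\to A^2$ has cone isomorphic to $A$. Thus $r$ is a unit, and $\nabla_s\star\Delta_s\simeq\one$. The other order follows by symmetry.

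(c) In the first case, $\cO(\mu)$ descends to $Y_s$. In the second, take $\lambda=\mu$ in \S\,\ref{rank-one-def}. The divisor $D$ is the zero locus of the map from the second tautological line to the first tautological quotient, so $\cO(D)=\cO(\mu)\boxtimes\cO(-s\mu)$. Therefore $\theta_\mu\star\Delta_s\simeq\nabla_s\star\theta_{s\mu}$, and we conclude by (b). \qed
\end{context}

\subsection{The weight estimate}

\begin{context}\label{costalk}
{\sc Lemma.}\;--- {\it We have $h(\one)=A$. Let $K\in\mathcal{C}$ be bounded below, and regard its local cohomology along the diagonal as a complex of $\Bv$-modules. If this complex has weights $<0$, then $h(K)=0$.}

{\it Proof.} Let $u_\beta$ be the coordinates on the open cell of $\mathcal{B}$ centred at $x_0$; they have positive weights. Consider the $\Tv$-stable affine open subset of $\Bv\times\mathcal{B}$ on which $x$ and $bx$ lie in this cell. There the diagonal is defined by the regular sequence $(u_\beta)$. The Steinberg scheme is defined by the regular sequence $(u_\beta(bx)-u_\beta(x))$, which also has positive weights and lies in the ideal $(u_\beta)$.

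Tate's resolution \cite[Thm.\;4]{Tate} is then a $\Tv$-equivariant resolution of $\one$ by finite free modules over the Steinberg scheme. It has one generator of weight $0$, in degree $0$, and all other generators have positive weight. Let $E$ be the local cohomology of $K$. The non-equivariant $\RHom(\one,K)$ is computed by mapping this resolution to $E$. It is thus built from $E$ and from twists of $E$ by negative weights, finitely many in each degree. Both assertions now follow from (\ref{Bcoh}), since $E=\cO(\Bv)$ for $K=\one$. \qed
\end{context}

\begin{context}\label{estimate}
{\sc Proposition.}\;--- {\it Let $\ut$ be any word in $S_0$, and let $\us$ be a reduced word for $w\in W_0$. Write $\Xi_{\ut}$ and $\nabla_{\us}$ for the corresponding convolution products. Let $\nabla_w^\circ\in\mathcal{C}$ be the $*$-pushforward of $\cO_{\St_w}$.
\begin{enumerate}[\normalfont (a)]
\item $h(\theta_\lambda\star\Xi_{\ut})=0$ for every dominant $\lambda\neq0$.
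\item There is a map $\nabla_{\us}\to\nabla_w^\circ$ inducing an isomorphism $h(\nabla_{\us}\star\Xi_{\ut})\simeq h(\nabla_w^\circ\star\Xi_{\ut})$ for all $\ut$.
\end{enumerate}}

{\it Proof.} (1) Let $(r_1,\dots,r_n)$ be the concatenation of $\us$ and $\ut$, and put $d=|w|$. For (a), we take $\us$ empty. Let $\mathcal{Q}$ be the Bott-Samelson scheme of chains $(x_0,x_1,\dots,x_n)$ in $\mathcal{B}$, starting at the base point, such that $x_{i-1}$ and $x_i$ have the same image in $\Gv/P_{r_i}^\vee$. Let $L_i$ be the relative tangent bundle of the $i$-th step, and let $D_i=\{x_{i-1}=x_i\}$. Put
\[
E_i=L_i(-D_i)\quad(i\leq d),\qquad E_i=L_i\quad(i>d).
\]
By \S\,\ref{rank-one-def} and base change, $\nabla_{\us}\star\Xi_{\ut}$ is the pushforward, along $(b,x)\mapsto(b,x_n)$, of the structure sheaf of a derived subscheme $\mathcal{Y}\subset\Bv\times\mathcal{Q}$. This subscheme is obtained by taking successively the zero loci of sections of $E_1,\dots,E_n$. As a complex on $\Bv\times\mathcal{Q}$, its structure sheaf is thus an iterated extension of shifts of the line bundles $\bigotimes_{i\in H}E_i^{-1}$, for $H\subset\{1,\dots,n\}$.

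(2) The $\Tv$-fixed points of $\mathcal{Q}$ are the sequences $\gamma=(v_0=1,v_1,\dots,v_n)$ in $W_0$ with $v_i\in\{v_{i-1},v_{i-1}r_i\}$. Call $i$ a {\it stay} if $v_i=v_{i-1}$. Let $\beta_i$ be the weight of $L_i$ at $\gamma$. It is negative exactly when $|v_ir_i|>|v_i|$.

The subsets $C_\gamma=\{x:x_i\in\Bv v_ix_0\mbox{ for all }i\}$ are $\Bv$-stable affine spaces paving $\mathcal{Q}$. At $\gamma$, the tangent space of $C_\gamma$ has the positive $\beta_i$ as weights, and the normal space has the negative ones. Filter local cohomology along $C_\gamma$ by the order of pole. Since functions on $\Bv\times C_\gamma$ have weights $\leq0$, a line bundle of weight $e$ at $\gamma$ has local cohomology along $\Bv\times C_\gamma$ of weights at most $e+\sum_{\beta_i<0}\beta_i$.

The weight of $\cO(D_i)$ at $\gamma$ is $\beta_i$ if $i$ is a stay, and $0$ otherwise. So $E_i$ has weight $0$ if $i\leq d$ is a stay, and weight $\beta_i$ in all other cases. Maximizing over $H$ in (1), we find that the weights of $\RG_{\Bv\times C_\gamma}(\cO_{\mathcal{Y}})$ are at most
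\begin{equation}\label{bound}
\sum_{\substack{i\leq d\ \mathrm{a\ stay}\\ \beta_i<0}}\beta_i\;\leq\;0.
\end{equation}

(3) The locus $\{x_n=x_0\}$ is a closed union of cells. By (\ref{bound}), the local cohomology of $\Xi_{\ut}$ along the diagonal has weights $\leq0$. Left convolution with $\theta_\lambda$ twists it by $-\lambda$. If $\lambda$ is dominant and not orthogonal to all coroots, the weights become negative, and \S\,\ref{costalk} gives (a). If $\lambda\neq0$ is orthogonal to all coroots, then the centre of $\Gv$ acts on $\theta_\lambda\star\Xi_{\ut}$ by a nontrivial character, and (a) holds too.

(4) Put $\partial=D_1\cup\dots\cup D_d$. When $\ut$ is empty, the complement of $\partial$ maps isomorphically onto the Schubert cell of $w$, and the part of $\mathcal{Y}/\Bv$ above it is $\St_w$. Restriction to this open part gives the map $\nabla_{\us}\to\nabla_w^\circ$. For any $\ut$, the fibre of $\nabla_{\us}\star\Xi_{\ut}\to\nabla_w^\circ\star\Xi_{\ut}$ is the pushforward of $\RG_\partial(\cO_{\mathcal{Y}})$, where now $\RG_\partial$ is the sheaf-theoretic functor.

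As $\us$ is reduced, $\partial$ is the union of the cells $C_\gamma$ having a stay $i\leq d$. At the first stay we have $v_i=r_1\cdots r_{i-1}$, so $|v_ir_i|>|v_i|$ and $\beta_i<0$. The bound (\ref{bound}) is therefore strictly negative for every cell in $\partial\cap\{x_n=x_0\}$. Now (b) follows from \S\,\ref{costalk}. \qed
\end{context}

\begin{context}\label{braid}
{\sc Corollary} (of \S\,\ref{rank-one} and \S\,\ref{estimate}).\;--- {\it The objects $\nabla_s$ $(s\in S_0)$ and $\theta_\lambda$ extend to a family of invertible coherent objects $\nabla_w$ $(w\in W)$, with $\nabla_{t_\lambda}=\theta_\lambda$ for $\lambda$ dominant. This family satisfies (H1)--(H4) with $A$ in place of $R$.}

{\it Proof.} (1) Let $\mathcal{C}_0$ be the thick subcategory generated by the $\Xi_{\ut}$. It is monoidal and contains $\nabla_s$ and $\Delta_s$ for $s\in S_0$. By \S\,\ref{rank-one}(b), it is stable under duals. For $K\in\mathcal{C}_0$ we have $\RHom(K,-)=h(-\star K^\vee)$, with $K^\vee$ the appropriate dual. So \S\,\ref{estimate}(b) gives
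\[
\RHom(K,\nabla_{\us})\simeq\RHom(K,\nabla_w^\circ)\qquad(K\in\mathcal{C}_0).
\]
The right side does not depend on the reduced word $\us$. By Yoneda's lemma in $\mathcal{C}_0$, neither does $\nabla_{\us}$. These are the braid relations for $W_0$. Taking $K=\one$, we also get $h(\nabla_{\us})=0$ for $w\neq1$, because $\St_w$ does not meet the diagonal.

(2) Let $\mathbb{B}$ be the braid group of $W$, with its standard elements $T_w$, and let $\mathbb{B}_0$ be that of $W_0$. The relations in (1) and in \S\,\ref{rank-one}(c), together with $\theta_\lambda\star\theta_\mu\simeq\theta_{\lambda+\mu}$, form the Bernstein presentation of $\mathbb{B}$ \cite[\S\,2.2]{MR}. We obtain a homomorphism from $\mathbb{B}$ to the group of isomorphism classes of invertible coherent objects. Let $\nabla_w$ be the image of $T_w$. Then (H1) and (H4) follow from the case of the generators.

(3) Let $w\notin W_0$. It lies in $W_0t_\lambda W_0$ for some dominant $\lambda\neq0$. Writing both $w$ and $t_\lambda$ in terms of the shortest element of this double coset, we get
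\begin{equation}\label{double}
\nabla_w\simeq b\star\theta_\lambda\star b'\quad\mbox{with $b,b'$ in the image of }\mathbb{B}_0.
\end{equation}
Conjugation by an invertible object does not change $h$. Hence $h(\nabla_w)\simeq h(\theta_\lambda\star b'\star b)$, which vanishes by \S\,\ref{estimate}(a) since $b'\star b\in\mathcal{C}_0$. With (1), this proves (H2).

(4) For $s\in S_0$, property (H3) was noted in \S\,\ref{rank-one-def}. For $s\notin S_0$, the element $T_s$ is conjugate in $\mathbb{B}$ to some $T_{s'}$ with $s'\in S_0$. Indeed, outside type $\widetilde{C}_n$ (including $\widetilde{A}_1$), the affine node is joined to a finite node by a simple bond, and we use the braid relation. In the remaining types, an element of $\Omega$ moves it to a finite node, because $\Gv_{\mathrm{der}}$ is simply-connected. Conjugating the triangle for $s'$ gives the triangle for $s$. \qed
\end{context}

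\subsection{Comparison between $\Ha$ and $\Hs$}

\begin{context}\label{generation}
{\sc Lemma.}\;--- {\it The thick subcategory generated by the $\nabla_w$ $(w\in W)$ is $D^b\mathrm{Coh}(\St)$.}

{\it Proof.} This subcategory is monoidal and contains the inverses of the $\nabla_w$. So it contains $\theta_\lambda\star\nabla_w$ for $\lambda\in X$ and $w\in W_0$. Such an object is supported on $\St_w$ and on lower strata. Away from the lower strata, it is the line bundle on $\St_w$ given by the character $-\lambda$. By induction on the strata, it suffices to show that these line bundles generate $D^b\mathrm{Coh}(\St_w)$ as a thick subcategory.

Put $B_w=\Bv\cap{}^w\Bv$. As $B_w$ is regular and affine, we need only treat an equivariant vector bundle $E$ on $B_w$. Its module of sections has weights bounded above. The part $E'$ of top weight is fixed by the unipotent radical. It is also a summand of $E|_{\Tv}$, hence a finite projective $A$-module. Thus $\cO\otimes_AE'$ is a summand of a sum of our line bundles. The map $\cO\otimes_AE'\to E$ is a subbundle along $\Tv$. It is then a subbundle everywhere, since our cocharacter contracts $B_w$ onto $\Tv$. We conclude by induction on the rank. \qed
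\end{context}

\begin{context}\label{spec-datum}
{\it Definition of $\Hs$.}\;--- Let $\Hs\subset\mathcal{C}$ be the full subcategory of objects supported over $\mathfrak{Z}$. Since $\mathfrak{Z}$ is $W_0$-stable, the two maps $\St\to\Tv$ give the same condition, and the functor $\RG_{\mathfrak{Z}}:\mathcal{C}\to\Hs$ is monoidal. After our choice of a generator of tame inertia, $\Hs$ is the spectral affine Hecke category of \cite[Sec.\;2]{Zhu}, with monodromy in $\Theta$. We keep the names $\one$, $\nabla_w$ and $m$ for the images of these objects under $\RG_{\mathfrak{Z}}$, and we take $\mathcal{M}=D_{\mathfrak{Z}}(R)$.
\end{context}

\begin{context}\label{proof-a}
{\sc Theorem.}\;--- {\it The category $\Hs$ is a Hecke datum. Consequently \S\,\ref{main}(a) holds.}

{\it Proof.} If $K$ is coherent and $h(K)$ is a perfect complex of $A$-modules, then
\[
\RHom(\RG_{\mathfrak{Z}}\one,\RG_{\mathfrak{Z}}K)=\RHom_A(\RG_{\mathfrak{Z}}A,h(K))=R\otimes_Ah(K).
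\]
So (H1)--(H4) follow from \S\,\ref{braid}. A coherent complex supported over $\mathfrak{Z}$ is a summand of its tensor product with some $\mathrm{Kos}(J)$, so (H5) follows from \S\,\ref{generation}. Now apply \S\,\ref{aut-datum} and \S\,\ref{recognition}. \qed
\end{context}

\section{Traces of Frobenius and Gelfand-Graev representations}\label{sec-tr}

\subsection{Passage to traces}

\begin{context}\label{frob-spec}
{\sc Lemma.}\;--- {\it Assume (\ref{star}). After a finite extension of $\Lambda$, the $q$-th power map gives $\Hs$ a Frobenius structure.}

{\it Proof.} The completions of $Y$, $Y_s$ and $Y_B$ along $\mathfrak{Z}$ are stacks of continuous representations of tame inertia, and $x\mapsto x^q$ is a compatible family of automorphisms of them. Pullback defines a monoidal autoequivalence $\phi$ of $\Hs$, acting on $R$ by $[q]$. It preserves the $\theta_\lambda$ and the maps $\Xi_s\to\one$ for $s\in S_0$. Hence it preserves all the $\nabla_w$.

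To make $\phi$ act on $\mathcal{M}$ and preserve $m$, it suffices to show that the points $\sigma^q$ and $\sigma\circ[q]$ of $\Gv(R^{W_0})$ are conjugate. They have the same image in $\Sigma$. At a closed point, $\sigma$ has finite order prime to $p$, so $\sigma^q$ has the same centralizer as $\sigma$. Both points are therefore regular.

By (\ref{star}), the centre of $\Gv$ is smooth over $\Lambda$. In this case the conjugation map from $\Gv\times\Sigma$ to the regular locus is smooth and surjective (see \cite[Sec.\;2]{BR2}; both properties can be checked on geometric fibres over $\Lambda$). The transporter between our two points is thus smooth and surjective over $R^{W_0}$. After a finite extension of $\Lambda$, it has a point over each residue field, and Hensel's lemma gives a section. \qed

The choice of this section is the choice mentioned in \S\,\ref{main}.
\end{context}

\begin{context}\label{zhu}
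{\sc Theorem.}\;\cite[Sec.\;2 and 4]{Zhu} --- {\it Let $F=\Fq(\!(t)\!)$. Write $\mathrm{Tr}$ for the categorical trace, and $[K]$ for the class of an object $K$ in it.
\begin{enumerate}[\normalfont (a)]
\item There is an equivalence $\mathrm{Tr}(\Ha,\phi)\simeq\mathrm{Shv}^{\mathrm{tame}}(\mathrm{Isoc}_G,\Lambda)$, under which $K\mapsto[K]$ is affine Deligne-Lusztig induction. The target contains $D(G(F),\Lambda)_0$ as a full subcategory.
\item If $K$ is supported on $G[\![t]\!]$, then $[K]=\cind_{G(O_F)}^{G(F)}\mathrm{DL}(K)$. Here $\mathrm{DL}$ is an exact functor to complexes of $\Lambda G(\Fq)$-modules, and $\mathrm{DL}(\Delta_w)=\RG_c(\dot{X}_w,\Lambda)[|w|]$, with $\dot{X}_w$ the Deligne-Lusztig torus covering attached to $w\in W_0$.
\item There is a fully faithful functor $\mathrm{Tr}(\Hs,\phi)\to\IC(\mathcal{X})$, under which $K\mapsto[K]$ is spectral Deligne-Lusztig induction, that is, pullback and pushforward along
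\[
\St\longleftarrow\mathcal{X}\times_YY_B\longrightarrow\mathcal{X}.
\]
\end{enumerate}}

These results are stated in loc.\;cit.\ for all tame monodromies at once, and they do not use any comparison between the two sides. Only characters $\chi$ with $\chi^q\in W_0\chi$ contribute to either trace. We therefore take $N$ to be the prime-to-$\ell$ part of $q^{|W_0|}-1$ from now on.

We shall also use the following result of Eteve \cite{Et2} (see also \cite[Sec.\;4]{Zhu}). If $K$ is an iterated extension of objects $\Delta_w$, and also an iterated extension of objects $\nabla_w$, with $w\in W_0$, then $\mathrm{DL}(K)$ is a projective $\Lambda G(\Fq)$-module placed in degree $0$.
\end{context}

\begin{context}\label{proof-b}
{\sc Corollary} (of \S\,\ref{recognition}, \S\,\ref{aut-datum}, \S\,\ref{frob-spec} and \S\,\ref{zhu}).\;--- {\it Statement \S\,\ref{main}(b) holds.}

Indeed, both Hecke data have Frobenius structures, so the equivalence commutes with $\phi$ and identifies the two traces. We denote the resulting fully faithful functor by $\mathbb{L}$.
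\end{context}

\subsection{The image of the Gelfand-Graev representation}

\begin{context}\label{big}
{\sc Lemma.}\;--- {\it Let $\Xi=\RG_{\mathfrak{Z}}\cO_{\St}\in\Hs$.
\begin{enumerate}[\normalfont (a)]
\item The complexes $\RHom(\Xi,\nabla_w)$ and $\RHom(\Delta_w,\Xi)$ are isomorphic to $R$ if $w\in W_0$, and vanish otherwise. Moreover $\Xi\in\mathcal{T}$.
\item $[\Xi]\simeq\cO_{\mathcal{X}}^{\oplus|W_0|}$.
\end{enumerate}}

{\it Proof.} (a) We compute in $\mathcal{C}$ and then complete. First,
\[
\RHom(\cO_{\St},\nabla_w)=\RG(Y_B,\nabla_w\star\cO_{Y_B}).
\]
Next, $\nabla_w\star\cO_{\St}=\mathrm{pr}_1^*(\nabla_w\star\cO_{Y_B})$, and $\mathrm{pr}_1^*\simeq\mathrm{pr}_1^!$ because the canonical bundles of $Y$ and $Y_B$ are trivial. So $\RHom(\Delta_{w^{-1}},\cO_{\St})=h(\nabla_w\star\cO_{\St})$ is the same complex.

The group $\mathbb{B}_0$ fixes $\cO_{Y_B}$, by \S\,\ref{rank-one}(a). By (\ref{double}), our complex is thus $\RG(Y_B,\cO(\lambda))$, where $\lambda$ is dominant and $w\in W_0t_\lambda W_0$. By (\ref{Bcoh}), this is $A$ if $\lambda=0$, and zero otherwise.

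Objects of $\mathcal{T}$ and their duals are summands of $\nabla$-filtered objects. Hence $\RHom(\Xi,K)$ and $\RHom(K,\Xi)$ lie in degree $0$ for all $K\in\mathcal{T}$. Since $\Xi\in\cH^0=K^b(\mathcal{T})$ by \S\,\ref{generation}, it follows that $\Xi\in\mathcal{T}$.

(b) By \cite{St2}, $A$ is free of rank $|W_0|$ over $A^{W_0}$. Consider the natural map of perfect complexes
\[
\cO_Y\otimes_{A^{W_0}}A\longrightarrow\pi_*\cO_{Y_B}.
\]
Its pullback to $\St$ gives a map $\Xi^{\oplus|W_0|}\to\Xi\star\Xi$ in $\mathcal{T}$. By \S\,\ref{section}, it becomes an isomorphism after applying $\V$. So it is an isomorphism, by \S\,\ref{ff}. As $\St\to Y$ is surjective, the support of the original cone does not meet the preimage of $\mathfrak{Z}$. By \S\,\ref{zhu}(c), $[\Xi]$ is the pullback of $\pi_*\cO_{Y_B}$ to $\mathcal{X}$, which lies over $\mathfrak{Z}$. This proves (b). \qed
\end{context}

\begin{context}\label{proof-c}
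{\sc Theorem.}\;--- {\it Statement \S\,\ref{main}(c) holds.}

{\it Proof.} (1) Suppose first that $F=\Fq(\!(t)\!)$. Let $K\in\Ha$ correspond to $\Xi$. By \S\,\ref{big}(a), its $*$- and $!$-restrictions to the stratum of $w$ vanish for $w\notin W_0$, and are those of $\Delta_w$ and $\nabla_w$ respectively for $w\in W_0$. So $K$ is an iterated extension of the $\Delta_w$ ($w\in W_0$), each occurring once, and likewise of the $\nabla_w$.

By \S\,\ref{zhu}, $\mathrm{DL}(K)$ is a projective module whose character (or the character of whose lift, if $\Lambda$ is a field) is
\[
\sum_{w\in W_0}(-1)^{|w|}\sum_{\theta\in\mathrm{Irr}\,T_w(\Fq)}R_{T_w}^G(\theta).
\]
By \cite[Prop.\;10.7]{DL}, this is $|W_0|$ times the character of $\Gamma_G$. Projective modules are determined by their characters, so $\mathrm{DL}(K)\simeq\Gamma_G^{\oplus|W_0|}$ (compare \cite{Et1}).

Put $\mathcal{N}=\mathbb{L}(\cind_{G(O_F)}^{G(F)}\Gamma_G)$. By \S\,\ref{big}(b), $\mathcal{N}^{\oplus|W_0|}\simeq\cO_{\mathcal{X}}^{\oplus|W_0|}$, so $\mathcal{N}$ is a line bundle. The restriction of $\mathcal{N}^{-1}\otimes\mathbb{L}$ to $D(G(F),\Lambda)_0$ is the required functor.

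(2) Now let $F$ be arbitrary. The stack $\mathcal{X}$ depends only on $q$, so it suffices to show the same for $D(G(F),\Lambda)_0$ together with its Gelfand-Graev object. Let $I_F$ be the Iwahori subgroup of $G(F)$, and let $I_{F,1}$ be the kernel of reduction to the special fibre of its Bruhat-Tits group scheme. Ganapathy \cite[Sec.\;3]{Gan} proves that the Hecke algebras of $(G(F),I_{F,1})$, for two fields with the same residue field, are isomorphic. The isomorphism is given by a bijection of double cosets which identifies the groups $I_F/I_{F,1}$. It is therefore defined over $\Lambda$.

The pro-$p$ radicals of the parahoric subgroups containing $I_F$ all lie between $I_{F,1}$ and $I_F$. The representations compactly induced from their trivial characters are projective generators of the depth-zero category \cite[Appendix]{Dat}. These generators, as well as $\cind_{G(O_F)}^{G(F)}\Gamma_G$, are cut out of $\cind_{I_{F,1}}^{G(F)}\Lambda$ by idempotents of $\Lambda[I_F/I_{F,1}]$. Ganapathy's isomorphism matches these idempotents, so the general case follows from (1). \qed

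{\it Remark.} Taking endomorphisms in (\ref{conj}) gives a ring isomorphism
\[
\mathrm{End}\big(\cind_{G(O_F)}^{G(F)}\Gamma_G\big)\simeq\Gamma(\mathcal{X},\cO_{\mathcal{X}}).
\]
Up to the question of normalization raised in \S\,\ref{main}, this is the isomorphism whose finite analogue is the comparison between $\mathsf{E}_G$ and $\mathsf{B}_{\Gv}$ in \cite{Li}.
\end{context}

\end{document}
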